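# The free factor graph of Aut(F_N) is relatively hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N\ge3$ we prove that the free factor graph of $\mathrm{Aut}(F_N)$ is hyperbolic relative to an explicit family of product regions, obtained by pushing a base point along a filling element. It follows that this graph has no quasi-flats of rank three, and that the Aut version of the co-surface graph is not hyperbolic. This answers three questions of Bestvina, Bridson and Wade.

## 1. Introduction

Let $F=F_N$ with $N\ge 3$. The vertices of the graph $\mathcal{AF}_N$ are the nontrivial proper free factors of $F$, not taken up to conjugacy, and its edges are inclusions. An element or subgroup is *filling* if it lies in no proper free factor.

The quotient of $\mathcal{AF}_N$ by conjugation is hyperbolic [BF1], and so is the free splitting graph $\mathcal S$ [HM1]. A base point changes the geometry. Hamenstädt [Ha] found quasi-flats in once-spotted disk graphs and, in even rank, in once-spotted sphere graphs. Her idea is to push the spot along a curve that meets every disk or sphere. The amount of twisting about this curve is then a Lipschitz function on the whole graph.

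Bestvina, Bridson and Wade [BBW] proved the analogue for $\mathcal{AF}_N$. Conjugation $\mathrm{ad}_b$ by a filling element has undistorted orbits. If $b$ is the boundary word of a surface with one boundary component, then $\mathrm{ad}_b$ and a pseudo-Anosov span a quasi-flat. To my knowledge these are the best previous results on the large-scale geometry of $\mathcal{AF}_N$. They ask:

* **Question 3.** Does $\mathbb Z^3$ embed quasi-isometrically in $\mathcal{AF}_N$?
* **Question 4.** Is $\mathcal{AF}_N$ relatively hyperbolic?
* **Question 5.** Is $\mathcal{AC}_N$ hyperbolic?

Here $\mathcal{AC}_N$ is obtained from $\mathcal{AF}_N$ by joining two factors if both are tethered subsurface subgroups of one surface with connected boundary and fundamental group $F$. A tether is an embedded arc to the base point, which lies on the boundary.

Write $\ell_T(b)$ for the translation length of $b$ in a free splitting $T$, counted in natural edges. Let $\mathcal B$ be the set of subgroups $\langle b\rangle$ such that $b$ is filling and $\ell_T(b)\le2$ for some $T$. An element of translation length one is primitive, so these are maximal cyclic subgroups. Put $\kappa=1000N^3$ and
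$$U(b)=\{T\in\mathcal S:\ell_T(b)\le\kappa\}.$$
Let $\mathcal A_b\subset\mathcal{AF}_N$ consist of the nontrivial stabilizers of vertices on the axis of $b$, in splittings $T\in U(b)$.

**Theorem A.** *The graph $\mathcal{AF}_N$ is hyperbolic relative to $\{\mathcal A_b:\langle b\rangle\in\mathcal B\}$. With uniform constants, $U(b)$ is quasiconvex in $\mathcal S$ and $\mathcal A_b$ is quasi-isometric to $U(b)\times\mathbb Z$. No $\mathcal A_b$ is coarsely dense.*

Relative hyperbolicity is meant in the metric sense of [DS, Si], as in Question 4.

**Corollary B.** *There is no quasi-isometric embedding $\mathbb Z^3\to\mathcal{AF}_N$.*

**Corollary C.** *The graph $\mathcal{AC}_N$ contains a quasi-flat of rank two. In particular it is not hyperbolic.*

**Corollary D.** *Let $\Phi\in\mathrm{Aut}(F)$ fix a filling element $b$. The orbit map $(i,j)\mapsto\Phi^i\mathrm{ad}_b^j(A)$ is a quasi-isometric embedding $\mathbb Z^2\to\mathcal{AF}_N$ if and only if the outer class of $\Phi$ has a filling attracting lamination.*

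Corollary D settles the case of partial pseudo-Anosovs left open in [BBW, §5]. We do not give the full classification of undistorted cyclic and abelian subgroups requested in Questions 1 and 2 there.

**Method.** We use Hamenstädt's twist functions for all $\langle b\rangle\in\mathcal B$ at once, on a graph of pointed splittings. The main step, Proposition 6.1, is a converse to her construction: every long, wide flat strip comes from point-pushing along such a $b$. The twist functions then isolate these strips from each other.

Sections and ladders come from work of Mosher, Mitra and Mj–Sardar on bundles; see [MS]. The treatment of illegal turns is inspired by [BF1, BR]. Lemmas 4.1 and 4.2 are variants of the Two Over All theorems of Handel–Mosher [HM3]. We prove them directly, using colouring and combing ideas from [HM1, BF2]. Section 5 uses a version of Guirardel's core [Gu] and Dunwoody's tracks [Du].

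Unless stated otherwise, constants depend only on $N$.

## 2. Splittings, sections and twisting

### Splittings and folds

A *splitting* is a minimal action of $F$ on a simplicial tree other than a point, with trivial edge stabilizers, up to equivariant homeomorphism. Vertices of valence at least three are *natural*, and they cut the tree into *natural edges*. There are at most $3N-3$ orbits of natural edges and $2N-2$ orbits of natural vertices.

Vertex stabilizers are proper free factors. They are nontrivial in a *one-edge* splitting, meaning one with a single orbit of natural edges. The graph $\mathcal S$ has splittings as vertices and collapse maps as edges. Its metric is $d$. A nonminimal tree stands for its minimal subtree.

A *morphism* $f:\Sigma\to T$ is an equivariant map sending edges to edges, after subdivision. Let $\operatorname{vol}\Sigma$ be the number of edge orbits in this subdivision. A *turn* is a pair of distinct edges at a vertex. It is *illegal* if the edges have the same image. A path is *legal* if it has no illegal turn.

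The morphism is *foldable* if every vertex has a legal turn. It is then injective on natural edges, and all maps in a factorization into folds are foldable maps of splittings. Since edge stabilizers are trivial, the orbit of an illegal turn is determined by the orbits of its two oriented natural edges. So a foldable map has at most $\nu=18N^2$ orbits of illegal turns.

We use three standard facts.

**(F1)** A morphism is a composition of Stallings folds. Each lowers the volume by one and moves distance at most two in $\mathcal S$. Hence $d(\Sigma,T)\le2\operatorname{vol}\Sigma$.

**(F2)** (Bounded backtracking.) Give length one to a nonempty invariant set of edges of $T$, and length zero to the others. If the preimage of this set has at most $n$ orbits, then $f([p,q])$ lies within distance $n-1$ of $[f(p),f(q)]$. Indeed, each fold contributes at most the length of the folded edge.

**(F3)** The graph $\mathcal S$ is hyperbolic, and fold factorizations of foldable maps are uniform reparametrized quasigeodesics. See [HM1], and [BF2, Appendix A] or [HM3, Part I] for this definition of foldable.

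### Sections

An oriented edge of $T$ points into a half-tree. Fix $o\in T$. The elements $g$ with $go$ in this half-tree accumulate on a nonempty proper clopen subset of $\partial F$, the *half-space* of the edge. It is independent of $o$, and is unchanged by subdivision or by collapsing other edges. Reversing the edge gives the complement.

For natural edges of one splitting, half-spaces are nested exactly as half-trees are. If an equivariant map sends one half-tree into another, the half-spaces are nested. For a natural vertex $p$, we write $p\in H$ if $p$ lies in the half-tree of $H$.

A *section* $m$ assigns a natural vertex $m(T)$ to every splitting $T$, so that for half-spaces $H$ of $T$ and $H'$ of $T'$,
$$m(T)\in H\ \text{ and }\ H\subset H'\quad\Longrightarrow\quad m(T')\in H'. \tag{2.1}$$
Sections commute with collapse maps. Write $[m,t]_T$ for the segment $[m(T),t(T)]$, and $|m,t|_T$ for its number of natural edges. Write $n\in[m,t]$ if $n(T)\in[m,t]_T$ for all $T$.

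The median of three sections is a section, because majority vote preserves (2.1). We may also use distinct points of $\partial F$ as arguments of the median. The majority orientation still points to a vertex, since the half-spaces along a ray have only one common point. In particular, every natural vertex lies on a section: choose three boundary points in different directions from it.

For $g\ne1$, a section $\operatorname{med}(g^{+\infty},g^{-\infty},m)$ is called *$g$-axial*. In every splitting it lies on the axis of $g$, or is the fixed point of $g$. Every natural vertex of an axis lies on such a section.

Combining (F2) and (2.1) gives:

**(F2′)** In the setting of (F2), let $\gamma$ be a legal subpath of $[m,t]_\Sigma$. An edge of $f(\gamma)$ lies in $[m,t]_T$ if the parts of $f(\gamma)$ on either side of it both have length at least $n$.

### The graphs X and X°

The vertices of $X$ are the pairs $(T,p)$ with $p$ a natural vertex of $T$. *Vertical* edges are the natural edges of each $T$. *Horizontal* edges join $(T,p)$ to its images under collapses. Each section embeds $\mathcal S$ isometrically in $X$, and each horizontal edge lies on a section. The group $\mathrm{Aut}(F)$ acts on $X$, with $\mathrm{ad}_g(T,p)=(T,gp)$.

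For $\langle b\rangle\in\mathcal B$ and a nontrivial proper free factor $A$, put
$$P_b=\{(T,p):T\in U(b),\ p\text{ on the axis of }b\},\qquad Q_A=\{(T,p):A\text{ fixes }p\}.$$
The set $Q_A$ lies on a single section, namely any $a$-axial section with $1\neq a\in A$.

Form $X^\circ$ from $X$ by joining $(T,p)$ to $(T,q)$ whenever both lie in one $P_b$. Its metric is $d^\circ$. Sections are isometric in $X^\circ$ too.

For sections $m,t$, nearest-point projection of each $T$ onto $[m,t]_T$ is 1-Lipschitz on both $X$ and $X^\circ$. Indeed, collapses preserve medians, and two points of an axis either have the same projection or both project into that axis. Thus, in either graph,
$$p,q\in[m,t]_T\quad\Longrightarrow\quad \operatorname{dist}(p,q)\le\operatorname{dist}(m(T),t(T)). \tag{2.2}$$
Choosing sections along a path in $X$ and projecting them to $[m,t]$ gives:

**(Chain)** If $d_X(m(S),t(S))\le R$, there are sections $m=m_0,\dots,m_{R+1}=t$ in $[m,t]$ and splittings $S_i$ with $d(S,S_i)\le R$ and $|m_{i-1},m_i|_{S_i}\le1$.

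### Twisting

The following is our form of the twist function of [Ha] and [BBW].

**Lemma 2.1.** *For each filling element $b$ there is a function $\tau_b:X\to\mathbb Z$ with these properties.*

1. *It is 1-Lipschitz, it satisfies $\tau_b(bx)=\tau_b(x)+1$, and it varies by at most one on each section.*
2. *It is monotone along segments of each $T$. Natural vertices $p,q$ on the axis of $b$ are at distance at most $\ell_T(b)(|\tau_b(p)-\tau_b(q)|+1)$ in $T$.*
3. *If $\langle c\rangle\in\mathcal B$ does not contain $b$, then $\tau_b$ varies by at most $\kappa+3$ on $P_c$.*

*Proof.* Choose a basis minimizing the length of $b$. The Whitehead graph of $b$ is then connected and has no cut vertex [BBW, §2].

Let $G$ be a half-space of $T$. In the Cayley tree, take a vertex farthest from $1$ whose shadow meets both $G$ and its complement. Each outgoing direction there lies in $G$ or in its complement, and both kinds occur. The Whitehead graph stays connected when the incoming direction is deleted. So a translate of the axis of $b$ takes a turn between directions of different kinds.

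Fix a forward half-space $H_0$ on the axis of $b$ in the Cayley tree. By the previous paragraph, each $T$ has a half-space $H_T$ with
$$bH_0\subset H_T\subset H_0 .$$
Its edge lies on the axis of $b$ in $T$. Define $\tau_b(T,p)=\max\{i:p\in b^iH_T\}$. We have $b^iH_T\subset b^{i-1}H_{T'}$ for all $T,T'$. With (2.1), this gives (1). Part (2) is immediate.

For (3), fix $T\in U(c)$. The axes of $b$ and $c$ share at most $\ell_T(b)+\kappa$ natural edges, since otherwise a nontrivial commutator would fix an edge. So $\tau_b$ varies by at most $\kappa+1$ on the axis of $c$ in $T$. Every point of $P_c$ is joined to that axis by a $c$-axial section. ∎

## 3. Greedy folding

**Lemma 3.1.** *Let $S,S'$ be one-edge splittings, with $S'$ unsubdivided. There is a sequence of foldable maps $\Sigma_0\to\dots\to\Sigma_r=S'$ in which $\Sigma_0$ collapses to $S$ and $d(\Sigma_j,\Sigma_{j+1})\le2\nu$. It is at bounded Hausdorff distance from a geodesic $[S,S']$. With legality measured by the maps to $S'$, the following hold.*

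1. *If $g$ is elliptic in $S$, its translation length in the subdivided tree $\Sigma_j$ is $\ell_{S'}(g)$.*
2. *For all sections $m,t$, the segment $[m,t]_{\Sigma_j}$ has at most $2|m,t|_S$ illegal turns.*
3. *One can assign equivariantly to each illegal turn $\theta$ of $\Sigma_j$ a section $n_\theta$ through its vertex, so that $n_\theta(S)\in[m,t]_S$ whenever $[m,t]_{\Sigma_j}$ takes the turn $\theta$.*

We call this a *greedy sequence* from $S$ to $S'$.

*Proof.* Replace each vertex of $S$ by a copy of the minimal subtree, or fixed point, of its stabilizer in $S'$. Attach the edges of $S$ equivariantly so that the two endpoints of an edge map to distinct vertices of $S'$. This is possible because $F$ fixes no point of $S'$.

This gives a foldable map $\Sigma_0\to S'$. (A vertex with nontrivial stabilizer always has a legal turn.) It satisfies (1). Every illegal turn involves an edge of $S$, so (2) holds for $j=0$.

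Obtain $q:\Sigma_j\to\Sigma_{j+1}$ by folding the two edges of every illegal turn of $\Sigma_j$. This is a composition of at most $\nu$ folds, so (F1) and (F3) give the distance statements.

Let $\theta=\{e_1,e_2\}$ be an illegal turn at $v\in\Sigma_{j+1}$. The edges mapping to $e_i$ form a connected subtree $K_i\subset\Sigma_j$. These two subtrees are disjoint, since otherwise $q$ would identify $e_1$ and $e_2$.

The bridge from $K_1$ to $K_2$ maps to a loop at $v$ that avoids both edges $e_i$. It therefore contains an illegal turn $\theta'$. Every component of the preimage of the half-tree beyond $e_i$ meets $K_i$ and misses the bridge. Hence the outward half-spaces $H_1,H_2$ of $\theta$ lie in the corresponding outward half-spaces of $\theta'$.

So if $[m,t]_{\Sigma_{j+1}}$ takes $\theta$, then $[m,t]_{\Sigma_j}$ takes $\theta'$. The image of the vertex of $\theta'$ projects to $v$ on $[m,t]_{\Sigma_{j+1}}$. Thus distinct turns of this segment give distinct turns $\theta'$, which proves (2).

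By iteration, $\Sigma_0$ has a turn whose outward half-spaces contain $H_1$ and $H_2$. Choose a section $n$ through its vertex $v_0$, and points $\xi_i\in H_i$. Put $n_\theta=\operatorname{med}(\xi_1,\xi_2,n)$. This section passes through $v_0$, so it lies in neither $H_i$, and hence it passes through $v$.

If $[m,t]$ takes $\theta$, then $v_0\in[m,t]_{\Sigma_0}$, and we collapse to $S$. Since $F$ acts freely on turns, the choices can be made equivariantly. ∎

**Lemma 3.2.**

1. *For every $R$ there is $R'$ such that two sections which are $R$-close in $X$ over $S$ and $S'$ are $R'$-close over every point of $[S,S']$.*
2. *The sets $U(b)$ for $\langle b\rangle\in\mathcal B$, and the projections of the sets $Q_A$ to $\mathcal S$, are uniformly quasiconvex.*
3. *Let $E$ be a one-edge splitting. Let $H\neq1$ be a nonfilling subgroup generated by elements moving a vertex $p\in E$ by at most $K$. Let $A$ be the smallest free factor containing $H$. Then $d_X((E,p),Q_A)$ is bounded in terms of $K$.*

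*Proof.* Take a greedy sequence, and suppose $|m,t|_S\le K$ and $|m,t|_{S'}\le K'$. A term of volume less than $K'$ is within $2K'$ of $S'$.

Let $\Sigma$ be a term with $\operatorname{vol}\Sigma\ge K'$. By (F2′), each of the at most $2K+1$ maximal legal subpaths of $[m,t]_\Sigma$ has at most $K'+2\operatorname{vol}\Sigma\le3\operatorname{vol}\Sigma$ edges. The longest natural edge has at least $\operatorname{vol}\Sigma/3N$ edges. The corresponding one-edge collapse $\bar\Sigma$ therefore satisfies
$$|m,t|_{\bar\Sigma}\le9N(2K+1). \tag{3.1}$$

(1) Apply (Chain) over $S$. Then, using (2.2), apply it over $S'$ to each consecutive pair. We get boundedly many pairs of sections, each at distance at most one in a splitting near $S$ and in a splitting near $S'$. Pass to one-edge collapses, and apply (3.1) and hyperbolicity to each pair.

(2) Apply (3.1) to $n$ and $bn$, with $n$ a $b$-axial section. It shows that a geodesic with ends in $U(b)$ stays near splittings $S'$ with $\ell_{S'}(b)\le K'$, where $K'$ is uniform.

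Now fold to such an $S'$ from a one-edge splitting $S$ with $\ell_S(b)=2$. The last term of volume at least $K'$ is near $S'$ and has a collapse in $U(b)$, by (3.1). If there is no such term, $S$ itself is near $S'$. So $U(b)$ is quasiconvex. The claim for $Q_A$ follows from Lemma 3.1(1).

(3) Choose at most $N$ nontrivial generators $h_i$ such that $A$ is the smallest free factor containing them. Fold to $E$ from a one-edge splitting $S$ in which $A$ is elliptic. In every term, the elements $h_i$ and $h_ih_j$ translate by at most $2K$ edges.

The last term of volume greater than $6NK$ has a natural edge longer than $2K$. In the corresponding collapse $E'$, all $h_i$ and $h_ih_j$ are elliptic. By Serre's lemma they have a common fixed vertex, and $A$ fixes it too. If there is no such term, put $E'=S$.

In both cases $d(E,E')$ is bounded in terms of $K$. An $h_1$-axial section passes within $K$ of $p$ and through the vertex of $E'$ fixed by $A$. ∎

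## 4. Legal segments spread out

**Lemma 4.1.** *For every $k$ there is $L$ with the following property. Let $f:\Sigma\to T$ be foldable with $d(\Sigma,T)\ge L$, and let $e',e''$ be natural edges of $T$, possibly equal. Then the image of some natural edge of $\Sigma$ contains $k$ translates of each of $e'$ and $e''$.*

*Proof.* After subdividing, choose edges in $e'$ and $e''$ lying in different orbits, and colour these orbits red and blue. Collapse all other edges of $T$, and their preimages. Call a vertex of the resulting domain *mixed* if it meets both colours. Let $M$ be the number of orbits of mixed vertices.

Fold red edges as long as possible, then blue edges, and so on. During a red phase, the tree obtained by collapsing the red edges does not change. The same holds for blue, so each phase moves distance at most two in $\mathcal S$.

Consider $\chi=\sum(1-\operatorname{rank}\operatorname{Stab}v)$, summed over orbits of mixed vertices. Initially $\chi\le M$, and always $\chi\ge-N$. A fold either merges two vertex orbits, adding their ranks, or raises one rank by one. It never produces a mixed vertex from unmixed ones. Hence $\chi$ never increases, and it drops whenever two mixed vertices are identified.

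A phase that identifies no two mixed vertices creates no illegal turn of the other colour. So there are at most $M+N+2$ phases.

Thus $M$ is large when $d(\Sigma,T)$ is large. There are boundedly many orbits of natural vertices and edges, so some natural edge has many changes of colour. Its image contains at least $k+2$ edges of each colour, and hence $k$ complete translates of both $e'$ and $e''$. ∎

When $d(\Sigma,T)$ is large, we can factor $f$ through several intermediate splittings that are far apart, and apply the lemma repeatedly. In this way the image of a single natural edge can be made to contain a translate of every natural edge of $T$. It can also be made to contain many nonoverlapping translates of the images of all natural edges of an intermediate splitting. We call this *going back further*.

Let $\gamma$ be a nontrivial edge path in $T$, and let $H^-,H^+$ be the outward half-spaces of its first and last edges. A splitting $T'$ *cuts* $\gamma$ if it has a half-space containing $H^-$ and disjoint from $H^+$. Call $\gamma$ *$R$-heavy* if $d_X(m(T),t(T))>R$ whenever $\gamma\subset[m,t]_T$. Both properties pass to translates and to longer paths.

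**Lemma 4.2.** *For every $R$ there is $L$ such that, if $f:\Sigma\to T$ is foldable and $d(\Sigma,T)\ge L$, the image of some natural edge is $R$-heavy and contains a translate of every natural edge of $T$.*

*Proof.* We first show, by induction on $R$, that for large $L$ some edge image is cut by every $T'$ with $d(T,T')\le R$. The case $R=0$ is trivial. In the inductive step the edge may depend on $T'$, since going back further gives one edge that works for all $T'$.

Let $d(T,T')=R+1$, and choose $T''$ adjacent to $T$ with $d(T'',T')=R$.

*Suppose $T$ collapses to $T''$.* Collapse the preimage edges of $\Sigma$ to obtain a morphism $\Sigma''\to T''$. It is foldable: a collapsed subtree with trivial stabilizer is finite, and a legal path entering it can be continued legally until it leaves. By induction, $T'$ cuts the image of a natural edge of $\Sigma''$. So it cuts the image of the corresponding natural edge of $\Sigma$.

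*Suppose $T''$ collapses to $T$.* The images of the edges at a vertex $v\in\Sigma$ lift to edges of $T''$ attached to the subtree over $f(v)$. Replace $v$ by the convex hull of their attaching points. This gives a splitting $\Sigma''$ collapsing to $\Sigma$, with a morphism to $T''$. It is foldable, because each leaf of a nondegenerate hull is an attaching point.

By induction and going back further, the image of some natural edge of $\Sigma''$ contains three nonoverlapping paths, each cut by $T'$ and each crossing every edge orbit. The middle path lies between two edges that survive in $T$. So $T'$ cuts the image of the corresponding natural edge of $\Sigma$. This completes the induction.

Going back further again, we find an edge image $\gamma$ containing $5(R+1)$ nonoverlapping paths, each cut by all $T'$ within distance $R$, and each containing a translate of every natural edge.

Suppose $\gamma\subset[m,t]_T$ and $d_X(m(T),t(T))\le R$. One of the segments $[m_{i-1},m_i]_T$ given by (Chain) contains three of these paths. The first and third give two distinct edges of $S_i$ separating $m_{i-1}$ from $m_i$. This is a contradiction. ∎

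**Proposition 4.3.** *For every $R$ there is $L$ with the following property. Let $\Sigma$ be a term of a greedy sequence at distance at least $L$ from its last term. Then $\Sigma$ has a one-edge collapse $E$ such that, if $[m,t]_\Sigma$ is legal and $|m,t|_E>18N$, then $d_X(m(\Theta),t(\Theta))>R$ for some later term $\Theta$.*

*Proof.* Choose terms $\Sigma=\Theta_{3N}\to\dots\to\Theta_0$ with consecutive ones far apart. For $j\ge1$, Lemma 4.2 gives a natural edge $e_j$ of $\Theta_j$ whose image in $\Theta_{j-1}$ is $R$-heavy and contains a translate of every natural edge.

Let $\mathcal E_j$ be the set of orbits of natural edges of $\Sigma$ whose image in $\Theta_j$ contains a translate of $e_j$. Then $\mathcal E_1\supset\dots\supset\mathcal E_{3N}\ne\emptyset$, so $\mathcal E_j=\mathcal E_{j+1}$ for some $j$.

Choose a natural edge $e$ of $\Sigma$ whose image in $\Theta_j$ contains the largest number $k$ of translates of $e_j$. Its orbit belongs to $\mathcal E_{j+1}$, so this image is $R$-heavy. Let $E$ be the one-edge collapse corresponding to $e$.

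Fix an edge of the subdivision inside $e_j$. The preimage of its orbit has at most $(3N-3)(k+2)<9Nk$ orbits. If $[m,t]_\Sigma$ is legal and contains $18N+1$ translates of $e$, then (F2′) shows that the image of the middle translate lies in $[m,t]_{\Theta_j}$. ∎

Note that the bound $18N$ does not depend on $R$.

## 5. Filling subgroups that are short in two distant splittings

**Proposition 5.1.** *For every $K$ there is $D$ with the following property. Let $H$ be a filling subgroup with at most $K$ generators. Let $S,S'$ be one-edge splittings, each with a vertex moved at most $K$ by every generator. If $d(S,S')>D$, then $H\le\langle b\rangle$ for some $\langle b\rangle\in\mathcal B$.*

*Proof.* **A square complex.** The two vertices give a vertex of $S\times S'$. Join it to its translates under the generators by shortest edge paths, and take the $F$-orbit. This gives a graph $Z_0$ with at most $k=2K^2$ edge orbits, and $H$ preserves one of its components.

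Enlarge $Z_0$ to a connected invariant cocompact graph. Then replace each fibre of the projection to $S$ by its convex hull. The result is a simply connected, invariant, cocompact subcomplex $C\subset S\times S'$. The group $F$ acts freely on its edges and squares.

The *valence* of an edge is the number of squares containing it. An edge of valence one is *free*. Collapse squares equivariantly until all free edges lie in $Z_0$.

The hyperplanes of $C$ are finite trees with trivial stabilizers. Modulo $F$ they form a finite forest whose vertices are the edge orbits of $C$, with the same valences. This forest has at most $k$ leaves. So it has at most $k$ vertices of valence at least three, and their valences sum to at most $3k$.

Call a pair $(C,Z)$ *admissible* if $C$ is a simply connected invariant cocompact subcomplex, and $Z$ is an invariant subgraph containing all its vertices, such that:

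* $Z$ has at most $2k$ edge orbits, of total valence at most $5k$;
* every edge outside $Z$ has valence zero or two;
* $H$ preserves a component $W$ of $Z$.

Adding to $Z_0$ all vertices, and all edges of valence at least three, gives an admissible pair. Choose an admissible pair with the fewest orbits of squares.

Consider an equivariant map from $C$ to $S$ or $S'$ that is transverse to the edge midpoints. Their preimage is a pattern of tracks, whose dual tree has a morphism to the target. Since $H$ is filling, $W$ meets every orbit of tracks in the minimal subtree. By (F1):

(†) *If the pattern meets $Z$ in $n$ orbits of points, its dual tree is within distance $2n$ of the target.*

If $C$ has no squares, the patterns of the two projections are disjoint. Their dual trees have a common refinement, and (†) bounds $d(S,S')$. So we may assume there is a square, and hence a free edge $e\subset Z$.

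**A surface.** Truncate the corners of the squares and glue them along the edges outside $Z$. This gives a surface on which $F$ acts freely and cocompactly. Each boundary component determines a possibly constant edge path in $Z$. Let $Y$ be the component of the surface containing $e$, and let $\beta$ be the boundary component through $e$.

Choose a maximal tree in the dual graph of $Y/\operatorname{Stab}Y$. Starting at $e$, collapse all squares of $F\cdot Y$ along this tree, obtaining a complex $C'$. The interior edges of $F\cdot Y$ that remain have valence zero; call them *chords*. Let $Z'$ be $Z$ with the open edges $F\cdot e$ removed. By minimality, $(C',Z')$ is not admissible. Hence:

(‡) *$H$ preserves no component of $Z'$.*

In particular $W$ contains a translate of $e$, and we may assume $e\subset W$.

Since $e$ is free, $ge$ lies on $\beta$ only if $g\beta=\beta$. If $\beta$ were a circle, its stabilizer would be trivial, and the rest of $\beta$ would join the ends of $e$ in $Z'$. This contradicts (‡). So $\beta$ is a line with infinite cyclic stabilizer $\langle b\rangle$. Let $\beta_0$ be its subarc between $e$ and $be$.

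**The subgroup is cyclic.** Let $\sigma\subset Y$ be an arc running closely parallel to $\beta_0$, from a point near the end of $e$ to a point near the beginning of $be$. It is a track in $C$, disjoint from its translates. Let $T_\sigma$ be the tree dual to $F\cdot\sigma$.

Suppose $F$ has no fixed point in $T_\sigma$. The pattern of the projection to $S$ crosses $\sigma$ at most $5k$ times, since it does so only beside midpoints of edges of $\beta_0$. Push these crossings along $\sigma$ and off the free edge $e$, by an equivariant homotopy of the projection.

The new pattern is disjoint from $F\cdot\sigma$. Each push adds two points on $e$, so it meets $Z$ in at most $12k$ orbits of points. By (†), $d(S,T_\sigma)\le24k+2$. The same holds for $S'$, which is impossible for large $D$.

Hence $T_\sigma$ is a star, with $F$ fixing its centre. The side of $\sigma$ away from $\beta_0$ is adjacent to $b\sigma$ too, so it is the centre. The region containing $\beta_0$ is therefore bounded by $\sigma$ alone.

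Let $W_0$ be the component of $Z'$ containing $\beta_0$. It lies in this region. Each translate of $e$ has a track near each of its ends, so the only such ends in $W_0$ are the two adjacent to $\beta_0$. Thus $W=\bigcup_i b^i(e\cup W_0)$, and the only translates of $e$ in $W$ are the $b^ie$. It follows that $H\le\langle b\rangle$.

**The length of $b$.** A lift of the maximal tree assembles squares into a polygon. Its boundary contains $e$ once, each orbit of chords twice, and otherwise only edges of $Z'$. In $\beta$, replace each $b^ie$ by the rest of the boundary of its polygon. This gives a $b$-periodic path in $C'$ crossing each orbit of chords twice per period.

The midpoints of an orbit of chords define a dual tree. If one of these trees has no global fixed point, it is a splitting in which $b$ has length at most two. Then $\langle b\rangle\in\mathcal B$.

Otherwise all these trees are stars. Whenever the periodic path enters a leaf region, it returns through the same chord. Delete these excursions, one orbit of chords at a time. The result is a $b$-invariant path in $Z'$, possibly constant. This contradicts (‡). ∎

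## 6. Flat strips come from point-pushing

**Proposition 6.1.** *There is $C$ such that for every $R$ there is $D$ with the following property. Suppose sections $m,t$ are $R$-close in $X^\circ$ over $S$ and $S'$. Let $T\in[S,S']$ be at distance at least $D$ from both ends. Then either $d_X(m(T),t(T))\le C$, or both points are within $d_X$-distance $C$ of a single $P_b$.*

*Proof.* We may assume that $S$ and $S'$ are one-edge splittings.

**Step 1: comparing the metrics.** If sections $a,a'$ satisfy $|a,a'|_E\le k$ for some splitting $E$, then for every splitting $\Theta$,
$$d_X(a(\Theta),a'(\Theta))\le\kappa(k+3)\,d^\circ(a(\Theta),a'(\Theta)). \tag{6.1}$$
To see this, project a geodesic of $X^\circ$ to the segments between $a$ and $a'$. Consider an added edge on this path, with ends in $P_b$. By Lemma 2.1, the values of $\tau_b$ at its ends differ by at most $k+2$. So it can be replaced by at most $\kappa(k+3)$ vertical edges.

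**Step 2: legal subpaths are short.** Take a greedy sequence from $S$ to $S'$, and a term $\Sigma$ uniformly close to $T$.

Suppose $a,a'\in[m,t]$ are at distance $18N+1$ in some splitting. By (2.2), (6.1) and Lemma 3.2(1), they are $R_1$-close in $X$ over all terms, where $R_1$ depends only on $R$.

For large $D$, Proposition 4.3 applies to $\Sigma$ with constant $R_1$. It gives a one-edge collapse $E$ such that every legal subpath of $[m,t]_\Sigma$ contains at most $18N$ edges of $E$. If $[m,t]_\Sigma$ is legal, the first alternative holds.

**Step 3: a subgroup.** Otherwise, let $\theta_1,\dots,\theta_r$ be the illegal turns of $[m,t]_\Sigma$ in order, and put $n_i=n_{\theta_i}$. Then $|n_i,n_{i+1}|_E\le18N$. By Lemma 3.1(3), (2.2) and (6.1), these two sections are $R_2$-close in $X$ over $S$, where $R_2$ depends only on $R$.

Form a graph whose vertices are the translates of the $\theta_i$, and whose edges are the translates of the pairs $\theta_i\theta_{i+1}$. It has at most $\nu$ orbits of vertices. Let $H$ be the stabilizer of the component of $\theta_1$. Then $H$ is generated by elements moving $\theta_1$ by at most $2\nu$, and $\theta_r$ is within distance $\nu$ of $H\theta_1$.

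Put $n=n_1$ and $K=36N\nu\le\kappa$. Each of these generators $h$ satisfies
$$|n,hn|_E\le K,\qquad d_X(n(S),hn(S))\le2\nu R_2. \tag{6.2}$$
Both $m(E)$ and $t(E)$ are within distance $K$ of the orbit $H\cdot n(E)$.

If $H$ is not filling, this orbit has uniformly bounded diameter in $X$, by Lemma 3.2(3). The first alternative holds.

**Step 4: the filling case.** Suppose $H$ is filling. At most $N$ of the generators already generate a filling subgroup $H_0$. By adding one more, we can arrange that $H_0$ is noncyclic if $H$ is.

Take a greedy sequence from $E$ to $S$. By (6.2) and Lemma 3.2(1), $n$ and $hn$ are $R_3$-close over all its terms, where $R_3$ depends only on $R$. By (2.2), so are any two sections in $[n,hn]$.

Let $L$ be the constant of Proposition 4.3 for $R_3$. Apply that proposition to a term at distance between $L$ and $L+2\nu$ from $S$. Together with Lemma 3.1(2), it gives a one-edge splitting $E'$ such that
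$$|n,hn|_{E'}\le18N(2K+1)$$
for all our generators. The distance $d(E',S)$ is bounded in terms of $R$, so $d(E,E')$ is large when $D$ is large.

Proposition 5.1 now gives $H_0\le\langle b\rangle\in\mathcal B$. Hence $H$ is cyclic and $H\le\langle b\rangle$. By (6.2), $E\in U(b)$ and $H\cdot n(E)$ lies within distance $K$ of the axis of $b$. The second alternative holds. ∎

## 7. The graph X° is hyperbolic

In this section, "near", "close" and $\approx$ refer to uniformly bounded distances. Each argument takes a bounded number of such steps.

We use two standard facts about projection to a quasiconvex set $V$ in a hyperbolic space. A geodesic from a point of $V$ to $v$ passes near the projection of $v$. If $v,w$ have distant projections, the geodesic between these projections is near both $V$ and $[v,w]$.

Put $\Delta_{m,t}(T)=d^\circ(m(T),t(T))$. This is a 2-Lipschitz function on $\mathcal S$. Two points of $P_b$ over $T,T'$ are at $d^\circ$-distance at most $d(T,T')+1$. So Proposition 6.1 gives a constant $C_0\ge2$ with this property:

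(∗) *For every $R$ there is $D$ such that, if $\Delta_{m,t}\le R$ at both ends of a geodesic, then $\Delta_{m,t}\le C_0$ at its points at distance at least $D$ from the ends.*

Let $V(m,t)=\{T:\Delta_{m,t}(T)\le C_0\}$. Call $m,t$ *adjacent* if this set is nonempty, and then write $\pi_{m,t}$ for nearest-point projection to it. From (∗) and (2.2) we obtain:

(i) Sections close over two points are close over the geodesic between them. If the two points are far enough apart, the sections are adjacent.

(ii) If $m,t$ are adjacent, then $V(m,t)$ is uniformly quasiconvex, and $m,t$ are close over $T$ exactly when $T$ is near $V(m,t)$.

(iii) If $m,t$ are adjacent and $n\in[m,t]$, then $\pi_{m,t}\approx\pi_{m,n}\circ\pi_{n,t}$. Indeed, $V(m,t)$ lies in both $V(m,n)$ and $V(n,t)$, and a point near both is near $V(m,t)$. Follow a geodesic starting in $V(m,t)$ until it leaves one of them.

(iv) For $n,n'\in[m,s]$, put $n\wedge n'=\operatorname{med}(m,n,n')$. Then $\Delta_{m,n\wedge n'}=\min(\Delta_{m,n},\Delta_{m,n'})$. If $n,n'$ are both adjacent to $m$, there is a point over which both are close to $m$. Indeed, by (i) the minimum is bounded along a geodesic from $V(m,n)$ to $V(m,n')$, and both functions are Lipschitz.

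For each vertex $x$ of $X^\circ$, fix a section $s_x$ through it. For a section $m$ we define a *gate* $\rho_m(x)\in\mathcal S$. Write $s=s_x$, and let $x$ lie over $S$.

If $m,s$ are adjacent, put $\rho_m(x)=\pi_{m,s}(S)$.

Otherwise, a *pointer* is a pair $(n,t)$ with $t\in[m,s]$ and $n\in[m,t]$, such that $n$ is adjacent to both $m$ and $t$, while $m,t$ are not adjacent. Pointers exist. In a chain from $m$ to $s$ given by (Chain), take the first $t=m_i$ not adjacent to $m$, and put $n=m_{i-1}\wedge t$.

By (i), the set $\pi_{m,n}(V(n,t))$ has bounded diameter. Let $\rho_m(x)$ be a point of it.

**Lemma 7.1.** *The gate is coarsely independent of the pointer. If $m'\in[m,s_x]$ is adjacent to $m$, then*
$$\rho_m(x)\approx\pi_{m,m'}(\rho_{m'}(x)). \tag{7.1}$$

*Proof.* Let $(n,t)$ and $(n',t')$ be pointers. By (iv), $(n\wedge t',t\wedge t')$ is a pointer with $V(m,n\wedge t')=V(m,n)$. Its second set $V(n\wedge t',t\wedge t')$ contains $V(n,t)$, so it gives coarsely the same gate as $(n,t)$. By symmetry we may assume $t=t'$.

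By (iv), there is a point $u$ over which $n,n'$ are both close to $m$, and a point $w$ over which both are close to $t$. The two gates are near $\pi_{m,n}(w)$ and $\pi_{m,n'}(w)$. These are coarsely the last points of $[u,w]$ over which $n$, respectively $n'$, is close to $m$. By (i), $n$ and $n'$ are close over all of $[u,w]$. So by (ii) the gates are close.

If $m,s$ are adjacent, (7.1) is (iii). Suppose they are not. If $m',s$ are adjacent, use the pointer $(m',s)$.

Otherwise take a pointer $(n,t)$ for $m'$. If $m,n$ are not adjacent, then $(m',n)$ is a pointer for $m$, and (7.1) follows. If they are adjacent, then $(n,t)$ is a pointer for $m$, and (7.1) follows from (iii). ∎

**Theorem 7.2.** *The graph $X^\circ$ is hyperbolic.*

*Proof.* We use Bowditch's criterion [Bo, Proposition 3.1]. A connected graph is hyperbolic if there are connected subgraphs $\mathcal L(x,y)$ containing $x$ and $y$ that have uniformly bounded diameter when $x,y$ are at distance at most one, and that form uniformly thin triangles. Uniformly coarsely connected sets suffice, by taking neighbourhoods. Put
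$$\mathcal L(x,y)=\bigcup_{m\in[s_x,s_y]}m\big([\rho_m(x),\rho_m(y)]\big).$$
This set contains $x$ and $y$. If $d^\circ(x,y)\le1$ and $x$ lies over $S$, then $S\in V(s_x,s_y)$. All the gates are then near $S$, and $\mathcal L(x,y)$ is bounded by (2.2).

*Coarse connectedness.* Any $m\in[s_x,s_y]$ is reached from $s_x$ by a finite monotone chain of adjacent sections. To obtain one, take a chain $(m_i)$ from (Chain), and put $m'_0=s_x$ and $m'_{i+1}=\operatorname{med}(m'_i,m_{i+1},m)$.

Let $n,n'$ be consecutive in this chain. By (7.1), $\rho_{n'}(x)$ is near $V(n,n')$, and $\rho_n(y)\approx\pi_{n,n'}(\rho_{n'}(y))$. So $[\rho_{n'}(x),\rho_{n'}(y)]$ passes near $\rho_n(y)$, over which $n$ and $n'$ are close.

*Thin triangles.* Let $c=\operatorname{med}(s_x,s_y,s_z)$. Consider a point $m(T)\in\mathcal L(x,y)$ with $T\in[\rho_m(x),\rho_m(y)]$. By symmetry assume $m(T)\in[s_x,c]_T$.

Put $m_1=\operatorname{med}(s_x,m,c)$ and $\pi=\pi_{m_1,m}$. Then $m_1(T)=m(T)$, so $T\in V(m_1,m)$. By (7.1),
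$$\rho_m(x)\approx\pi\rho_{m_1}(x),\qquad\rho_{m_1}(y)\approx\pi\rho_m(y).$$
Hence $T$ is near $[\rho_m(x),\rho_{m_1}(y)]$, which in turn is near $[\rho_{m_1}(x),\rho_{m_1}(y)]$. So we may replace $m$ by $m_1$, and assume $m\in[s_x,c]$.

If $T$ is near $[\rho_m(x),\rho_m(z)]$, then $m(T)$ is near $\mathcal L(x,z)$. Otherwise $T$ is near $[\rho_m(z),\rho_m(y)]$, and these two gates are far apart.

In that case $m$ and $c$ are adjacent, since a pointer inside $[m,c]$ would define both gates. By (7.1), the two gates are coarsely the projections of $\rho_c(z)$ and $\rho_c(y)$ to $V(m,c)$. So $T$ is near both $V(m,c)$ and $[\rho_c(z),\rho_c(y)]$. Thus $m(T)$ is near $c(T)$, which is near $\mathcal L(z,y)$. ∎

## 8. Proof of Theorem A

Sections are isometric in $X^\circ$. The set $Q_A$ lies on one section, and $P_b$ is within distance one of $n(U(b))$ for any $b$-axial section $n$. By Lemma 3.2(2), all these sets are uniformly quasiconvex in $X^\circ$.

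**Lemma 8.1.** *In $X^\circ$, the nearest-point projections to $P_b$ of the sets $Q_A$, and of the sets $P_c$ with $\langle c\rangle\ne\langle b\rangle$, have uniformly bounded diameter.*

*Proof.* By quasiconvexity, it suffices to bound, in terms of $R$, the diameter of the part of $P_b$ within distance $R$ of the other set.

Suppose points of $P_b$ over $S$ and $S'$ are within distance $R$ of $P_c$. Choose a $b$-axial section $n$ and a $c$-axial section $n'$. For every $i$, the sections $b^in$ and $c^in'$ are $(2R+2)$-close in $X^\circ$ over $S$ and $S'$. If $d(S,S')$ is large in terms of $R$, Proposition 6.1 applies to them at the midpoint $T$.

By Lemma 2.1, the values of $\tau_b$ at $b^in(T)$ and $c^in'(T)$ differ by an amount tending to infinity with $i$. So for large $i$ the first alternative fails, and the set in the second alternative must be $P_b$. Using $\tau_c$ instead, it must be $P_c$. This contradiction bounds $d(S,S')$, and hence the $d^\circ$-distance between the two points.

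For $Q_A$, choose $1\ne a\in A$. This element fixes $Q_A$ pointwise, so a point of $P_b$ within $R$ of $Q_A$ is within $2R$ of $P_{aba^{-1}}$. Since $a$ is not filling and $\langle b\rangle$ is malnormal, $\langle aba^{-1}\rangle\neq\langle b\rangle$. The first case applies. ∎

Let $\Gamma$ be obtained from $X$ by adding, for each nontrivial proper free factor $A$, a vertex $v_A$ joined to all points of $Q_A$.

**Lemma 8.2.** *The map $A\mapsto v_A$ is a quasi-isometry $\mathcal{AF}_N\to\Gamma$. It takes $\mathcal A_b$ to a set at Hausdorff distance at most two from $P_b$.*

*Proof.* The map is 2-Lipschitz. For $x=(T,p)$, let $\mathcal A(x)$ be the set of stabilizers of the images of $p$ in the one-edge collapses of $T$. If $A\in\mathcal A(x)$, then $v_A$ is within distance two of $x$. This gives coarse surjectivity and the last assertion.

Adjacent vertices of a one-edge splitting have stabilizers at distance at most four in $\mathcal{AF}_N$. For $F=A*A'$, use the factor $\langle a,a'\rangle$, with $a\in A$ and $a'\in A'$ primitive. For an HNN splitting $F=A*\langle t\rangle$, use $\langle a,t\rangle$. These factors are proper because $N\ge3$.

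Since $N\ge3$, every vertex of a two-edge splitting is within distance two of a vertex with nontrivial stabilizer. It follows that $\mathcal A(x)$ has diameter at most $18$.

Along a horizontal edge the sets $\mathcal A(x)$ are nested. Along a vertical edge they come within distance four of each other. If $x\in Q_A$, every member of $\mathcal A(x)$ contains $A$. So $x\mapsto\mathcal A(x)$ and $v_A\mapsto A$ define a coarsely Lipschitz inverse. ∎

Let $\widehat\Gamma$ be obtained from $\Gamma$ by adding a cone vertex $v_b$ over each $P_b$. Coning off uniformly quasiconvex subsets of a hyperbolic graph preserves hyperbolicity [KR, Proposition 2.6]. Applied to $X^\circ$, this shows that $\widehat\Gamma$ is hyperbolic.

Both $\tau_b$ and the projection to $P_b$ are coarsely Lipschitz on $X$. By Lemmas 2.1 and 8.1, both have uniformly bounded variation on each $Q_A$ and each other $P_c$. So for $x,y\in P_b$ lying over $S,S'$,
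$$d(S,S')+|\tau_b(x)-\tau_b(y)|\le C\,d_{\widehat\Gamma\smallsetminus v_b}(x,y). \tag{8.1}$$
Conversely, moving along a $b$-axial section and then along the axis gives
$$d_X(x,y)\le d(S,S')+\kappa\big(|\tau_b(x)-\tau_b(y)|+2\big). \tag{8.2}$$
Thus $P_b$ is uniformly quasi-isometric to $U(b)\times\mathbb Z$, in each of $X$, $\Gamma$ and $\widehat\Gamma\smallsetminus v_b$.

Join points of $P_b$ at distance at most a large uniform constant. This gives a connected graph quasi-isometric to $P_b$. Attach to $\Gamma$ the combinatorial horoballs [GM] over these graphs. By Sisto [Si, Theorem 1.1], a geodesic space is hyperbolic relative to a uniformly coarsely connected family exactly when this cusped space is hyperbolic. We check a linear isoperimetric inequality.

Take a loop of length $n$ in the cusped space. Replace each maximal subpath in a horoball by two edges through the corresponding $v_b$. The resulting loop in $\widehat\Gamma$ bounds a diagram with $O(n)$ faces of bounded perimeter. Splitting faces at repeated vertices, we may assume that each face passes through each $v_b$ at most once.

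At a corner $x,v_b,y$ of a face, the rest of the face joins $x$ to $y$ while avoiding $v_b$. By (8.1) and (8.2), we can replace the corner by a path of bounded length in the graph on $P_b$. The faces become loops of bounded length in the cusped space.

Around each vertex of the diagram labelled $v_b$, the new paths and the removed subpaths form a loop in a horoball. These loops have total length $O(n)$. Horoballs satisfy a uniform linear isoperimetric inequality [GM, §3], so the original loop has area $O(n)$.

Hence $\Gamma$ is hyperbolic relative to the sets $P_b$. Relative hyperbolicity is invariant under quasi-isometries [DS, §5], so Lemma 8.2 transfers this to $\mathcal{AF}_N$.

Finally, given $\langle b\rangle$, choose a different conjugate $\langle c\rangle$. The function $\tau_c$ is coarsely Lipschitz and unbounded on $\Gamma$, but bounded on $P_b$. So $P_b$ is not coarsely dense. This proves Theorem A. ∎

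Omitting the vertices $v_A$, the same proof shows that the pointed splitting graph $X$ is hyperbolic relative to the sets $P_b$.

## 9. The corollaries

**Proof of Corollary B.** In a relatively hyperbolic space, a quasi-flat of rank at least two lies in a bounded neighbourhood of a peripheral set [DS, §5]. A quasi-flat of rank three would therefore embed quasi-isometrically in $\mathcal S\times\mathbb R$. Passing to asymptotic cones would embed $\mathbb R^3$ topologically in the product of an $\mathbb R$-tree and a line. This is impossible, because compact subsets of that product have topological dimension at most two. ∎

For the other two corollaries we use [HM2, Theorem 1.1]: an outer automorphism is loxodromic on $\mathcal S$ if and only if it has a filling attracting lamination, and otherwise its orbits are bounded.

**Proof of Corollary D.** We may replace $b$ by its maximal root. Fix a one-edge splitting $S$.

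Suppose $\Phi$ is loxodromic on $\mathcal S$. The element $b$ has the same length in all the splittings $\Phi^iS$. Proposition 5.1 then gives $\langle b\rangle\in\mathcal B$.

The automorphism $\Phi$ preserves $P_b$. For $x\in P_b$ we have $\tau_b(\Phi^ib^jx)-\tau_b(x)=j+O(|i|)$, since $\tau_b$ is Lipschitz. The displacement in $\mathcal S$ grows linearly in $|i|$. By (8.1), the orbit map is a quasi-isometric embedding.

If $\Phi$ is not loxodromic, the splittings $\Phi^iS$ stay at bounded distance from $S$. Let $x$ lie on the axis of $b$ in $S$. Using $b$-axial sections, we see that all the points $\Phi^ib^jx$ lie in a bounded neighbourhood of the quasi-line $\langle b\rangle x$. So they do not form a quasi-flat. ∎

Suppose $\Phi$ is induced by a pseudo-Anosov on a surface $Y$, extended by the identity, and $\pi_1Y\le F$ contains a filling element $b$. Then the attracting lamination fills $F$. Indeed, a free factor carrying a leaf meets a conjugate of $\pi_1Y$ in a finitely generated subgroup carrying that leaf. Such a subgroup has finite index, since the lamination is minimal and filling in every finite cover of $Y$. So the factor contains a conjugate of a power of $b$, and is not proper. In particular, Corollary D applies to the partial pseudo-Anosovs of [BBW, §5].

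**Proof of Corollary C.** Write $F=\langle x,y,z_1,\dots,z_{N-2}\rangle$, and put
$$w=z_1^3\cdots z_{N-2}^3,\qquad b=[x,y]\,w.$$
Apart from multiple edges, the Whitehead graph of $b$ is that of the surface word $[x,y]z_1^2\cdots z_{N-2}^2$, which is a cycle through all vertices. So $b$ is filling, by Whitehead's cut vertex lemma. It has length two in the splitting with stable letter $x$. Hence $\langle b\rangle\in\mathcal B$.

The boundary word of a surface with connected boundary vanishes in $H_1(F;\mathbb Z/2)$. The element $b$ does not, so it is not such a word.

We have $F=\langle x,y,w\rangle*_{\langle w\rangle}\langle z_1,\dots,z_{N-2}\rangle$. The first factor is the group of a two-holed torus with boundary curves $b$ and $w$. A pseudo-Anosov on this torus extends to an automorphism fixing $b$, which is loxodromic on $\mathcal S$ by the remark above. Hence $U(b)$ contains a quasi-line, and $P_b$ contains a quasi-flat.

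We claim that $A\mapsto v_A$ is a Lipschitz map $\mathcal{AC}_N\to\widehat\Gamma\smallsetminus v_b$. Let the vertex $A$ be a tethered subsurface subgroup of a surface with boundary word $c$. Then $A$ contains a nontrivial element $a$ represented by an embedded loop at the base point.

Separating the ends of this loop gives a properly embedded arc. It is essential, because $c$ is filling and $a$ is not. In the dual splitting $E$, the element $c$ has length two, the base vertex $p$ lies on its axis, and $a$ moves $p$ by at most two. So $\langle c\rangle\in\mathcal B$ and $(E,p)\in P_c$.

By Lemma 3.2(3), $(E,p)$ is uniformly close to $Q_{A_0}$ for a nontrivial free factor $A_0\le A$. Thus $v_A$ is uniformly close to $P_c$ in $\Gamma$. Since $\langle c\rangle\ne\langle b\rangle$, the claim follows.

By (8.1) and (8.2), the quasi-flat in $P_b$ remains quasi-isometrically embedded in $\mathcal{AC}_N$. ∎
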